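# Small dominating families on $\omega_1$, and a $\Delta$-set with $2^{\aleph_0}<2^{\aleph_1}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** For any cardinal $\kappa\ge\aleph_2$ we construct a model of $\mathrm{MA}+2^{\aleph_0}=\aleph_2$ and a cofinality-preserving extension of it with at least $\kappa$ reals, in which every function $\omega_1\to\omega$ is dominated by a function from the smaller model. So the cofinality of $\omega^{\omega_1}$ can be smaller than $2^{\aleph_1}$, and even smaller than $2^{\aleph_0}$. This solves a problem of Jech and Prikry. It also follows that a $\Delta$-set can exist when $2^{\aleph_0}<2^{\aleph_1}$, hence when there is no $Q$-set. This answers a question of Reed, restated by Leiderman and Szeptycki. The same models answer a question of Kunen on dense subfamilies of $[\omega_1]^{\omega_1}$. No large cardinals are used.

## 1. Introduction

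A space $X$ is a *$\Delta$-space* if for every decreasing sequence $\langle D_n:n<\omega\rangle$ of subsets of $X$ with empty intersection there is a decreasing sequence of open sets $V_n\supseteq D_n$ with empty intersection. A *$\Delta$-set* is an uncountable set of reals that is a $\Delta$-space. A *$Q$-set* is an uncountable set of reals all of whose subsets are relatively $G_\delta$. Every $Q$-set is a $\Delta$-set.

There is a $Q$-set if and only if there is a separable normal nonmetrizable Moore space (see [Ta]). Przymusiński [Pr] proved that there is a $\Delta$-set if and only if there is a separable countably paracompact nonmetrizable Moore space. The existence of a $Q$-set implies $2^{\aleph_0}=2^{\aleph_1}$. The first problem in Leiderman and Szeptycki's paper on $\Delta$-spaces asks for the analogue.

**Problem 1** (Reed [Re]; [LS, Problem 1.3]). Does the existence of a $\Delta$-set imply $2^{\aleph_0}=2^{\aleph_1}$?

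Let $\operatorname{cof}(\omega^{\omega_1})$ be the least size of a family of functions $\omega_1\to\omega$ that dominates every such function everywhere. By diagonalization it is at least $\aleph_2$.

If there is a $\Delta$-set, then $\operatorname{cof}(\omega^{\omega_1})\le 2^{\aleph_0}$. Indeed, take a $\Delta$-set $X$ of size $\aleph_1$ and a function $f:X\to\omega$, and expand the sets $\{y:f(y)>n\}$ to open sets $V_n$ as above. Then $y\mapsto\min\{n:y\notin V_n\}$ dominates $f$, and there are only $2^{\aleph_0}$ sequences of open sets. So a negative answer to Problem 1 requires a positive answer to the following problem.

**Problem 2** (Jech and Prikry [JP1, JP2]; [Mi, Problem 8.1]). Is $\operatorname{cof}(\omega^{\omega_1})<2^{\aleph_1}$ consistent?

We also treat a neighbouring problem.

**Problem 3** (Kunen; [Mi, Problem 8.4]). Is it consistent that $2^{\aleph_1}>\aleph_2$ and there is $\mathcal F\subseteq[\omega_1]^{\omega_1}$ of size $\aleph_2$ such that every uncountable subset of $\omega_1$ contains a member of $\mathcal F$?

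### Previous results

Jech and Prikry [JP1, JP2] proved that $\operatorname{cof}(\omega^{\omega_1})=2^{\aleph_1}$ if $2^{\aleph_0}\le\aleph_2$, and also if $2^{\aleph_0}<\min(2^{\aleph_1},\aleph_{\omega_1})$. Watson [Wa] connected Problem 2 with closed discrete subsets of separable countably paracompact spaces. For functions into an uncountable regular cardinal, the analogous strict inequality is consistent by work of Brendle; see the discussion in [vdV], where Problem 2 is recorded as open.

Knight [Kn] published a model with a $\Delta$-set that is not a $Q$-set. Leiderman and Szeptycki [LS] report that this proof is not understood, and ask for another. Problem 1 is recorded as open in [LS] and [CR]. I know of no earlier solution of any of the three problems.

### New results

**Theorem A.** Assume $2^{\aleph_0}=\aleph_1$ and $2^{\aleph_1}=\aleph_2$, and let $\kappa\ge\aleph_2$ be a cardinal. There are cofinality-preserving generic extensions $V\subseteq W\subseteq W[x]$, where $x:\kappa\times\omega\to2$, with the following properties.

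1. $W\models\mathrm{MA}+2^{\aleph_0}=2^{\aleph_1}=\aleph_2$.
2. For every $f:\omega_1\to W$ in $W[x]$ there is a sequence $\langle F_\xi,\varphi_\xi:\xi<\omega_1\rangle\in W$ such that each $F_\xi\subseteq\kappa\times\omega$ is finite, $\varphi_\xi$ is a function on $2^{F_\xi}$, and $f(\xi)=\varphi_\xi(x\restriction F_\xi)$. In particular, every function $\omega_1\to\omega$ in $W[x]$ is dominated everywhere by one in $W$.
3. Every uncountable subset of $\omega_1$ in $W[x]$ has an uncountable subset in $W$.
4. In $W[x]$, $2^{\aleph_0}=(\kappa^{\aleph_0})^V$ and $2^{\aleph_1}=(\kappa^{\aleph_1})^V$.

The following consistency results are relative to ZFC.

**Corollary B.** It is consistent that $2^{\aleph_0}$ is arbitrarily large, $\operatorname{cof}(\omega^{\omega_1})=\aleph_2$, and there is a family $\mathcal F$ as in Problem 3. Thus Problems 2 and 3 have positive answers.

**Corollary C.** It is consistent that $2^{\aleph_0}=\aleph_{\omega_1}<2^{\aleph_1}$ and there is a $\Delta$-set. Thus Problem 1 has a negative answer. In this model there is no $Q$-set and every separable normal Moore space is metrizable, but there is a separable, locally compact, countably paracompact Moore space that is not normal.

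By the theorem of Jech and Prikry quoted above, $\aleph_{\omega_1}$ is the least possible value of the continuum in Corollary C. We also obtain a new proof of Knight's theorem, with $2^{\aleph_0}=\aleph_2$ (Proposition 6.2).

### Method

The generic $x$ is added by partial functions $\kappa\times\omega\to2$ of size at most $\aleph_1$, drawn from a family that is directed under inclusion modulo finite sets. The family is built so that a fusion argument can handle $\aleph_1$ dense sets at once. A preparatory forcing $\mathbb T$ adds a ccc algebra together with names for the members of the family. The main step is Lemma 3.2, which gives lower bounds for suitable $\omega_1$-sequences in $\mathbb T$.

Several ideas are borrowed. The final forcing is of Silver–Grigorieff type [Gr]. Obtaining fusion conditions generically goes back to Jensen [Je]; see also [Ve]. Forcing with approximations to a ccc forcing is a technique of Shelah; see, for example, [GKSW]. Our directed family is related to Koszmider's strong chains [Ko]. Apart from standard forcing theory, the proof of Theorem A is self-contained.

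## 2. The preparatory forcing

Fix $V$ and $\kappa$ as in Theorem A. Stronger conditions are smaller. For a Boolean algebra $\mathbb B$, put $\mathbb B^+=\mathbb B\setminus\{0\}$. We write $\mathbb B\lessdot\mathbb B'$ if $\mathbb B$ is a complete subalgebra of $\mathbb B'$, and then regard $\mathbb B$-names as $\mathbb B'$-names. Boolean values are written $\|\cdot\|$.

Put $I=\kappa\times\omega$. A *column* is a set $\{\alpha\}\times\omega$. A *pattern* is a function $p:I\to\{0,1,*\}$, where $*$ means "undecided". Its *support* is $\{u:p(u)\ne *\}$.

For values, let $\varepsilon\sqsubseteq\varepsilon'$ mean that $\varepsilon=*$ or $\varepsilon=\varepsilon'$. For patterns we use the following notation.

- $p\sqsubseteq q$ means $p(u)\sqsubseteq q(u)$ for all $u$. Adding "off $N$" restricts this to $u\notin N$.
- $p\sqsubseteq^*q$ and $p=^*q$ mean that $p\sqsubseteq q$, respectively $p=q$, off a finite set.
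- $p\sqsubseteq_Fq$ means $p\sqsubseteq q$ and $p\restriction F=q\restriction F$.

A *patch* is a finite partial function $s$ from $I$ to $\{0,1,*\}$. If $p$ is a pattern or a patch, then $p[s]$ is the function equal to $s$ on $\operatorname{dom}s$ and to $p$ elsewhere.

**Definition.** A *stage* is a triple $t=(\mathbb B_t,Y_t,p_t)$ such that:

- $\mathbb B_t$ is a ccc complete Boolean algebra of size at most $\aleph_1$, whose underlying set is a subset of $\omega_2$;
- $Y_t$ is a union of $\aleph_1$ columns;
- $p_t$ is a $\mathbb B_t$-name for a pattern that has support contained in $Y_t$ and has infinitely many stars in every column.

We identify the name $p_t$ with the function $(u,\varepsilon)\mapsto\|p_t(u)=\varepsilon\|$ on $Y_t\times\{0,1,*\}$.

**Definition.** Let $t,t'$ be stages with $\mathbb B_t\lessdot\mathbb B_{t'}$ and $Y_t\subseteq Y_{t'}$. A *$(t',t)$-witness* for $b\in\mathbb B_{t'}^+$ is a pair $(c,s)$, where $c\in\mathbb B_t^+$ and $s$ is a patch with domain in $Y_t$, such that
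$$c'\wedge b\wedge\|p_t[s]\sqsubseteq_Fp_{t'}\|\ne0$$
for every $c'\le c$ in $\mathbb B_t^+$ and every finite $F\subseteq Y_t$.

Let $\mathbb T$ be the set of stages. Put $t'\le t$ if $\mathbb B_t\lessdot\mathbb B_{t'}$, $Y_t\subseteq Y_{t'}$, and every $b\in\mathbb B_{t'}^+$ has a $(t',t)$-witness.

Informally, $p_{t'}$ almost extends $p_t$, and a condition in the quotient algebra can insist on changing only finitely many coordinates of $Y_t$.

A witness for $b$ is also a witness for every larger element. Moreover,
$$\text{if $(c,s)$ is a witness for $b$ and $b\le d\in\mathbb B_t$, then $c\le d$.}\tag{2.1}$$
Otherwise $c'=c\wedge\neg d$ would violate the definition.

**Lemma 2.1.**

(a) If $(c',s')$ is a $(t'',t')$-witness for $b$, and $(c,s)$ is a $(t',t)$-witness for $c'$, then $(c,s[s'\restriction Y_t])$ is a $(t'',t)$-witness for $b$. The relation $\le$ is a preorder.

(b) If $t'\le t$, then $\Vdash p_t\sqsubseteq^*p_{t'}$.

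(c) Let $q$ be a $\mathbb B_t$-name for a pattern with support in $Y_t$, such that $\Vdash q\sqsubseteq^*p_t$. Then there is a stage $t'$ with $t'\le t\le t'$ and $\Vdash q\sqsubseteq p_{t'}$.

(d) If $\mathbb B_t\lessdot\mathbb B_{t'}$, $Y_t\subseteq Y_{t'}$ and $\Vdash p_{t'}\restriction Y_t=p_t\restriction Y_t$, then $t'\le t$.

(e) If $t'\le t$, there is a countable $E\subseteq Y_t$ such that $b\wedge\|p_t\restriction F=p_{t'}\restriction F\|\neq0$ for all $b\in\mathbb B_t^+$ and all finite $F\subseteq Y_t\setminus E$.

*Proof.* (a) Let $d\le c$ be in $\mathbb B_t^+$ and let $F\subseteq Y_t$ be finite. Then $d'=d\wedge c'\wedge\|p_t[s]\sqsubseteq_Fp_{t'}\|$ is a nonzero element of $\mathbb B_{t'}$ below $c'$. Hence
$$d'\wedge b\wedge\|p_{t'}[s']\sqsubseteq_Fp_{t''}\|\ne0.$$
This element forces $p_t[s][s'\restriction Y_t]\sqsubseteq_Fp_{t'}[s']\sqsubseteq_Fp_{t''}$. Transitivity follows. For reflexivity use the witness $(b,\emptyset)$.

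(b) Taking $F=\emptyset$ shows that densely many conditions force $p_t\sqsubseteq^*p_{t'}$.

(c) Keep $\mathbb B_t$ and $Y_t$. Let $p_{t'}$ equal $q$ on the support of $q$ and $p_t$ elsewhere. Then $\Vdash p_{t'}=^*p_t$, so $t'$ is a stage. Given $b$, choose a nonzero $c\le b$ and a patch $s$ with domain in $Y_t$ such that $c\Vdash p_{t'}=p_t[s]$. Then $(c,s)$ is a witness for $b$. Thus $t'\le t$, and symmetrically $t\le t'$.

(d) If $c$ is the projection of $b$ to $\mathbb B_t$, then $(c,\emptyset)$ is a witness for $b$.

(e) By (2.1), the first coordinates of witnesses for $1$ are dense in $\mathbb B_t$. Choose countably many witnesses $(c_n,s_n)$ for $1$ with $\bigvee_nc_n=1$. Put $E=\bigcup_n\operatorname{dom}s_n$. Every $b\in\mathbb B_t^+$ meets some $c_n$, so $E$ works. ∎

**Lemma 2.2.** $\mathbb T$ has the $\aleph_3$-chain condition.

*Proof.* Consider $\aleph_3$ stages. Since $\aleph_2^{\aleph_1}=\aleph_2$, we may assume that they have the same algebra, that the sets $Y_t$ form a $\Delta$-system, and that the names $p_t$ agree on the root. Any two of them can be glued to a stage on $Y_t\cup Y_{t'}$. By Lemma 2.1(d), this stage extends both. ∎

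## 3. Towers and their limits

Let $\delta\le\omega_1$ be a nonzero limit ordinal. A *chain* of length $\delta$ is a sequence $\langle t_i,N_i:i<\delta\rangle$, where $t_i=(\mathbb B_i,Y_i,p_i)$ is a stage and $N_i\subseteq Y_i$ is countable, such that:

**(T1)** If $i\le j<\delta$, then $t_j\le t_i$, $N_i\subseteq N_j$, and $\Vdash$ "$p_i\sqsubseteq p_j$ off $N_i$".

To a chain we associate a forcing $\mathbb A_\delta$. Its conditions are the triples $(i,b,w)$, where $i<\delta$, $b\in\mathbb B_i^+$, and $w$ is a patch with domain in $Y_i$, such that for every $u\in\operatorname{dom}w$:

**(A1)** if $u\notin N_i$, then $b\Vdash w(u)=p_i(u)$;

**(A2)** if $k\le i$ and $u\notin N_k$, then $b\Vdash p_k(u)\sqsubseteq w(u)$.

Put $(j,c,v)\le(i,b,w)$ if
$$j\ge i,\qquad c\le b,\qquad v\supseteq w,\qquad c\Vdash p_i[w]\sqsubseteq p_j[v].$$
By (T1), both (A1) and (A2) hold at any coordinate $u$ for which $b\Vdash w(u)=p_i(u)$. For a limit $\gamma<\delta$, the forcing $\mathbb A_\gamma$ of the initial segment consists of the conditions with $i<\gamma$.

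A *limit* of the chain is a stage $t_\delta=(\mathbb B_\delta,Y_\delta,p_\delta)$ with $Y_\delta=\bigcup_{i<\delta}Y_i$, together with a dense embedding $a\mapsto[a]_\delta$ of $\mathbb A_\delta$ into $\mathbb B_\delta^+$, such that:

**(L1)** For all $i<\delta$, $t_\delta\le t_i$ and $\Vdash$ "$p_i\sqsubseteq p_\delta$ off $N_i$".

**(L2)** If $a=(i,b,w)\in\mathbb A_\delta$, then $[a]_\delta\le b$ and $[a]_\delta\Vdash p_i[w]\sqsubseteq_{\operatorname{dom}w}p_\delta$.

So $(i,b,w)$ promises that $p_\delta$ extends $p_i[w]$ and agrees exactly with $w$, including its stars.

A chain is a *tower* if it also satisfies the following.

**(T2)** For all $i<\delta$, $\Vdash p_i\sqsubseteq p_{i+1}$. Moreover, $b\wedge\|p_i\restriction F=p_{i+1}\restriction F\|\ne0$ for all $b\in\mathbb B_i^+$ and all finite $F\subseteq Y_i\setminus N_{i+1}$.

**(T3)** For every nonzero limit $\gamma<\delta$, $N_\gamma=\bigcup_{i<\gamma}N_i$, and $t_\gamma$ is a limit of the chain below $\gamma$, with a fixed embedding $[\,\cdot\,]_\gamma$.

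**(T4)** If $\delta=\omega_1$, then $\bigcup_iN_i=\bigcup_iY_i$.

In Lemmas 3.1–3.3 we fix a tower of length $\delta$.

**Lemma 3.1.** Let $a=(i,b,w)\in\mathbb A_\delta$.

(a) (*Freezing.*) If $b'\le b$ is in $\mathbb B_i^+$ and $F\subseteq Y_i$ is finite, there is $(i,b'',w')\le a$ with $b''\le b'$, $\operatorname{dom}w'=\operatorname{dom}w\cup F$, and $b''\Vdash p_i[w']=p_i[w]$.

(b) (*Lifting.*) If $i\le j<\delta$, there is a condition $(j,c,w)\le a$ with the same patch $w$.

*Proof.* (a) Choose $b''\le b'$ in $\mathbb B_i^+$ deciding $p_i\restriction F$. Add to $w$ the decided values on $F\setminus\operatorname{dom}w$.

(b) Use induction on $j$. Given $(j,c,w)\le a$, put $F=\operatorname{dom}w\setminus N_{j+1}$ and $c'=c\wedge\|p_j\restriction F=p_{j+1}\restriction F\|$. By (T2), $(j+1,c',w)$ is a condition below $(j,c,w)$.

If $j>i$ is a limit, then $a\in\mathbb A_j$. By (L2), $(j,[a]_j,w)$ is a condition below $a$. ∎

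**Lemma 3.2.** $\mathbb A_\delta$ is ccc.

*Proof.* Suppose first that $\delta$ is countable. Among uncountably many conditions there are two, $(i,b,w)$ and $(i,b',w')$, with the same $i$, with $w\restriction N_i=w'\restriction N_i$, and with $b\wedge b'\ne0$. By (A1), $(i,b\wedge b',w\cup w')$ is a common extension.

Now let $\delta=\omega_1$. Let conditions $a_\gamma=(j_\gamma,b_\gamma,w_\gamma)$ be given for all nonzero countable limit ordinals $\gamma$. We find two that are compatible. By lifting, assume $j_\gamma\ge\gamma$. Write $q_\gamma$ for the name $p_{j_\gamma}[w_\gamma]$.

*Step 1: reflect $a_\gamma$ below $\gamma$.* Choose a $(t_{j_\gamma},t_\gamma)$-witness $(c_\gamma,s_\gamma)$ for $b_\gamma$. Choose $r_\gamma=(i_\gamma,d_\gamma,v_\gamma)\in\mathbb A_\gamma$ with $[r_\gamma]_\gamma\le c_\gamma$. By lifting, freezing, and lifting again, all within $\mathbb A_\gamma$, we may assume that
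$$\operatorname{dom}s_\gamma\cup(\operatorname{dom}w_\gamma\cap Y_\gamma)\subseteq\operatorname{dom}v_\gamma,\qquad R_\gamma:=\operatorname{dom}v_\gamma\cap N_\gamma\subseteq N_{i_\gamma}.$$
Consequently,
$$N_\gamma\setminus R_\gamma\ \text{ is disjoint from the domains of $v_\gamma$, $s_\gamma$ and $w_\gamma$.}\tag{3.1}$$
Put
$$e_\gamma=[r_\gamma]_\gamma\wedge b_\gamma\wedge\|p_\gamma[s_\gamma]\sqsubseteq_{R_\gamma}p_{j_\gamma}\|,\qquad z_\gamma=v_\gamma[s_\gamma][w_\gamma]\restriction R_\gamma.$$
The choice of the witness gives $e_\gamma\in\mathbb B_{j_\gamma}^+$, and (L2) gives $e_\gamma\le d_\gamma$. We claim that
$$e_\gamma\Vdash\quad q_\gamma\restriction R_\gamma=z_\gamma,\quad\text{and}\quad p_{i_\gamma}\sqsubseteq p_\gamma\sqsubseteq q_\gamma\ \text{ off }R_\gamma.\tag{3.2}$$
On $R_\gamma$, the element $e_\gamma$ forces $p_\gamma=v_\gamma$ and $p_{j_\gamma}=p_\gamma[s_\gamma]$. This gives the first assertion. Off $N_\gamma$, the second assertion follows from (T1) and from (A2) for $a_\gamma$. On $N_\gamma\setminus R_\gamma$ it follows from (3.1), from (L2) for $r_\gamma$, and from the definition of $e_\gamma$.

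Finally, choose a $(t_{j_\gamma},t_{i_\gamma})$-witness $(c'_\gamma,s'_\gamma)$ for $e_\gamma$. By (2.1), $c'_\gamma\le d_\gamma$.

*Step 2: thin out.* By Fodor's lemma and the countability of the sets $N_i$, there is an uncountable set $S$ on which $i_\gamma$, $R_\gamma$ and $z_\gamma$ have constant values $i$, $R$ and $z$. Using (T4), shrink $S$ to an uncountable set such that, for $\beta<\gamma$ in $S$,
$$j_\beta<\gamma\quad\text{and}\quad\operatorname{dom}w_\beta\cup\operatorname{dom}s'_\beta\subseteq N_\gamma.$$
Since $\mathbb B_i$ is ccc, we can fix $\beta<\gamma$ in $S$ with $c'_\beta\wedge c'_\gamma\ne0$. We show that $a_\beta$ and $a_\gamma$ are compatible. Put
$$F=\operatorname{dom}v_\gamma\setminus R\subseteq Y_i\setminus N_\gamma,\qquad F'=\operatorname{dom}w_\beta\setminus R\subseteq N_\gamma\setminus R.$$
The sets $R,F,F'$ are pairwise disjoint, and $F$ is disjoint from the domains of $w_\beta$ and $s'_\beta$.

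*Step 3: combine $a_\beta$ with $r_\gamma$.* Apply the witness $(c'_\beta,s'_\beta)$ to $c'_\beta\wedge c'_\gamma$ and $F$. This shows that
$$b'=c'_\gamma\wedge e_\beta\wedge\|p_i\restriction F=p_{j_\beta}\restriction F\|$$
is a nonzero element of $\mathbb B_{j_\beta}$. Note that $b'\le d_\gamma\wedge b_\beta$. Put
$$v'=v_\gamma\cup(w_\beta\restriction F'),\qquad r'=(j_\beta,b',v').$$
By (A1) for $r_\gamma$, the element $b'$ forces $v'\restriction F=p_i\restriction F=p_{j_\beta}\restriction F$. Hence
$$b'\Vdash p_{j_\beta}[v']=q_\beta\ \text{ off }R.\tag{3.3}$$

We check (A1) and (A2) for $r'$. On $F$ they hold because $v'$ is forced to agree with $p_{j_\beta}$. On $F'$ they are inherited from $a_\beta$. On $R\subseteq N_i$, (A1) is vacuous, while (A2) concerns only indices $k<i$ and is inherited from $r_\gamma$. Thus $r'\in\mathbb A_\gamma$.

Moreover, $r'\le r_\gamma$. Indeed, $j_\beta>i$, $b'\le d_\gamma$ and $v'\supseteq v_\gamma$. Off $\operatorname{dom}v_\gamma$, the element $b'$ forces $p_i\sqsubseteq q_\beta=p_{j_\beta}[v']$, by (3.2) for $\beta$ and (3.3).

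*Step 4: return to $a_\gamma$.* We have $[r']_\gamma\le[r_\gamma]_\gamma\le c_\gamma$. The witness $(c_\gamma,s_\gamma)$ therefore shows that
$$b''=[r']_\gamma\wedge b_\gamma\wedge\|p_\gamma[s_\gamma]\sqsubseteq_{R\cup F'}p_{j_\gamma}\|$$
is a nonzero element of $\mathbb B_{j_\gamma}$. It lies below $e_\gamma$ and below $b'\le e_\beta$. It forces the following.

- On $R$: $q_\beta=z=q_\gamma$, by (3.2).
- Off $R$: $q_\beta=p_{j_\beta}[v']\sqsubseteq p_\gamma\sqsubseteq q_\gamma$, by (3.3), (L2) for $r'$, and (3.2).
- On $F'$: $q_\beta=v'=p_\gamma=p_{j_\gamma}=q_\gamma$, by (L2) for $r'$, the definition of $b''$, and (3.1).

Thus $b''\Vdash q_\beta\sqsubseteq_{\operatorname{dom}w_\beta}q_\gamma$. It follows that $w_\beta\cup w_\gamma$ is a function, and that $b''$ forces $w_\beta$ to agree with $p_{j_\gamma}$ on $\operatorname{dom}w_\beta\setminus\operatorname{dom}w_\gamma$. So $(j_\gamma,b'',w_\beta\cup w_\gamma)$ is a condition, and it extends both $a_\beta$ and $a_\gamma$. ∎

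**Lemma 3.3.** The tower has a limit.

*Proof.* Let $\mathbb B_\delta$ be the Boolean completion of $\mathbb A_\delta$, with canonical map $[\,\cdot\,]_\delta$. It is ccc by Lemma 3.2. Since $|\mathbb A_\delta|\le\aleph_1$, CH gives $|\mathbb B_\delta|\le\aleph_1$.

For a generic filter $\Gamma\subseteq\mathbb A_\delta$ and $k<\delta$, put
$$H_k=\{c\in\mathbb B_k: b\le c\text{ for some }(i,b,w)\in\Gamma\}.$$
This is a filter. It is generic for $\mathbb B_k$: any condition can be lifted to an index $i\ge k$, and its Boolean part can then be shrunk below a member of any given dense subset of $\mathbb B_k$.

Hence $c\mapsto\|c\in\dot H_k\|$ is a complete homomorphism $\mathbb B_k\to\mathbb B_\delta$. It is injective, since $(k,c,\emptyset)$ forces $c\in\dot H_k$ when $c\neq0$. These embeddings cohere, since $H_k=H_l\cap\mathbb B_k$ for $k\le l$. Rename the elements of $\mathbb B_\delta$ so that the embeddings are inclusions and the underlying set is a subset of $\omega_2$. Then $[(i,b,w)]_\delta\le b$.

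By lifting and freezing, the union of the patches occurring in $\Gamma$ is a function on $Y_\delta=\bigcup_iY_i$. Let $p_\delta$ name this function, extended by stars outside $Y_\delta$.

This pattern has infinitely many stars in each column. Indeed, given a column contained in $Y_\delta$, lift any condition to some $(i,b,w)$ with that column contained in $Y_i$. Shrink $b$ to force $p_i(u)=*$ at an arbitrarily high point $u\notin\operatorname{dom}w$ of the column, and freeze $\{u\}$. Thus $t_\delta=(\mathbb B_\delta,Y_\delta,p_\delta)$ is a stage.

Let $a=(i,b,w)\in\Gamma$, $k<\delta$ and $u\in Y_\delta$. Choose $(j,c,v)\in\Gamma$ below $a$ with $j\ge k$ and $u\in\operatorname{dom}v$. Then $c\in H_j$, so $p_i[w](u)\sqsubseteq v(u)=p_\delta(u)$. If $u\notin N_k$, then (A2) also gives $p_k(u)\sqsubseteq p_\delta(u)$. This proves (L2) and the second half of (L1).

It remains to show $t_\delta\le t_i$. For $a=(j,b,w)$, freezing and (L2) show that $(b,w)$ is a $(t_\delta,t_j)$-witness for $[a]_\delta$. If $j\ge i$, then $t_j\le t_i$, so Lemma 2.1(a) yields a $(t_\delta,t_i)$-witness for $[a]_\delta$. The elements $[a]_\delta$ with $j\ge i$ are dense, by lifting. ∎

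**Building towers.** We can now build a tower of length $\omega_1$ from any stage $t_0$, choosing at each successor step *any* $t_{i+1}\le t_i$ with $\Vdash p_i\sqsubseteq p_{i+1}$.

To do so, start with $N_0=\emptyset$. When $t_k$ is chosen, fix a surjection $h_k:\omega_1\to Y_k$. Put
$$N_{i+1}=N_i\cup E\cup\{h_k(l):k,l\le i\},$$
where $E$ is given by Lemma 2.1(e) for $t_{i+1}\le t_i$. At countable limits use Lemma 3.3 and take the union of the sets $N_i$. Then (T1)–(T4) hold. By Lemma 3.3 the resulting tower has a limit $t_{\omega_1}$, which extends every $t_i$.

**Corollary 3.4.** The intersection of $\aleph_1$ dense open subsets of $\mathbb T$ is dense.

*Proof.* Build a tower from a given stage, choosing $t_{i+1}$ in the $i$th dense open set. By Lemma 2.1(b),(c) we can arrange $\Vdash p_i\sqsubseteq p_{i+1}$. The limit belongs to all the given sets. ∎

## 4. The model $W$

Let $G\subseteq\mathbb T$ be generic over $V$. By Corollary 3.4 and Lemma 2.2, $V[G]$ has no new $\omega_1$-sequences of elements of $V$, and all cofinalities are preserved.

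Every subset of $G$ of size at most $\aleph_1$ has a lower bound in $G$. Indeed, such a set belongs to $V$, and we can apply Corollary 3.4 to the sets $\{t':t'\le t\text{ or }t'\perp t\}$ for its members $t$. Also, by Lemma 2.1(d), every subset of $I$ of size at most $\aleph_1$ is contained in $Y_t$ for some $t\in G$.

Let $\mathbb B_G=\bigcup_{t\in G}\mathbb B_t$. This is a Boolean algebra of size at most $\aleph_2$, and the inclusions $\mathbb B_t\subseteq\mathbb B_G$ preserve suprema. Every subset of $\mathbb B_G$ of size at most $\aleph_1$ belongs to $V$ and is contained in some $\mathbb B_t$ with $t\in G$. Hence $\mathbb B_G$ is ccc and countably complete, and therefore complete.

Let $H\subseteq\mathbb B_G$ be generic over $V[G]$, and put
$$W=V[G][H].$$
Cofinalities are preserved. Counting names gives
$$(2^{\aleph_1})^W=\aleph_2,\qquad(\kappa^\mu)^W=(\kappa^\mu)^V\quad\text{for }\mu\in\{\aleph_0,\aleph_1\}.\tag{4.1}$$

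**Lemma 4.1.** $W\models\mathrm{MA}_{\aleph_1}$.

*Proof.* In $V[G]$, let $\dot P$ be a $\mathbb B_G$-name for a ccc poset on a subset of $\omega_1$, and fix names for $\aleph_1$ dense subsets of it. All these names can be taken to be $\mathbb B_t$-names in $V$, for some $t\in G$. We may assume that $t$ forces "$\mathbb B_G$ forces that $\dot P$ is ccc".

Let $t'\le t$. Then $\mathbb B_{t'}$ forces over $V$ that $\dot P$ is ccc, since an uncountable antichain would remain one in the full extension by generics containing $t'$. By CH, the completion of $\mathbb B_{t'}*\dot P$ has size at most $\aleph_1$. By Lemma 2.1(d), replacing $\mathbb B_{t'}$ by a suitable copy of this completion gives a stage below $t'$.

By density, such a stage belongs to $G$. Then $H$ provides a filter on $P$ meeting the given dense sets. ∎

Together with (4.1), this proves Theorem A(1).

## 5. The final forcing

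When working in $W$, we write $p_t$ also for the interpretation of that name by $H\cap\mathbb B_t$, for $t\in G$. Define
$$\mathbb Q=\{q: q\text{ is a pattern and }q=^*p_t\text{ for some }t\in G\},$$
with $q'\le q$ if $q\sqsubseteq q'$.

By Lemma 2.1(b), each $q\in\mathbb Q$ satisfies $q\sqsubseteq^*p_t$ for all sufficiently strong $t\in G$. For such $t$, a finite modification of $p_t$ extends $q$. In the same way, two conditions are compatible unless one has value $0$ and the other has value $1$ at some coordinate. Supports have size at most $\aleph_1$, so (4.1) and the $\Delta$-system lemma show that $\mathbb Q$ has the $\aleph_3$-chain condition.

**Lemma 5.1 (Fusion).** In $W$, let $q\in\mathbb Q$ and let $D_\xi\subseteq\mathbb Q$ be dense open for $\xi<\omega_1$. There are $q^*\le q$ and finite sets $F_\xi\subseteq I$ such that $q^*[\sigma]\in D_\xi$ for all $\xi<\omega_1$ and all $\sigma\in2^{F_\xi}$.

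*Proof.* Call a finite set $F$ *$\xi$-good for* $p\in\mathbb Q$ if $p[\sigma]\in D_\xi$ for all $\sigma\in2^F$. Since $D_\xi$ is open,
$$\text{if $F$ is $\xi$-good for $p$, and $p\sqsubseteq p'$ off $F$ with $p'\in\mathbb Q$, then $F$ is $\xi$-good for $p'$.}\tag{5.1}$$

Work in $V$. Fix a $\mathbb T*\dot{\mathbb B}_G$-name for $\langle D_\xi:\xi<\omega_1\rangle$ that is forced outright to be a sequence of dense open subsets of $\mathbb Q$. Write $t\Vdash^*\psi$ if $(t,1)$ forces $\psi$ in this two-step iteration.

*Claim.* For every stage $t$, every $\xi<\omega_1$ and every finite $F\subseteq I$, there is $t'\le t$ such that $\Vdash p_t\sqsubseteq p_{t'}$ and $t'\Vdash^*$ "$F$ is $\xi$-good for $p_{t'}$".

*Proof of the claim.* Let $G'\ni t$ be generic for $\mathbb T$. In every extension of $V[G']$ by $\mathbb B_{G'}$ there is $r\in\mathbb Q$ such that $p_t\sqsubseteq r$ and $F$ is $\xi$-good for $r$. To see this, list $2^F$ as $\sigma_1,\dots,\sigma_m$ and start with $r_0=p_t$. Choose $r'_l\in D_\xi$ extending $r_{l-1}[\sigma_l]$, and put $r_l=r'_l[p_t\restriction F]$. Then $r=r_m$ works.

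So in $V[G']$ there are a countable maximal antichain $\{b_n\}$ of $\mathbb B_{G'}$, stages $t^n\in G'$, and patches $s_n$, such that $b_n$ forces that $p_{t^n}[s_n]$ is such an $r$. These countably many data form a sequence in $V$. Choose $t''\in G'$ that forces the data to have this property, extends $t$ and every $t^n$, and satisfies $b_n\in\mathbb B_{t''}$ and $\operatorname{dom}s_n\subseteq Y_{t''}$ for all $n$.

Let $\dot r$ be the $\mathbb B_{t''}$-name that equals $p_{t^n}[s_n]$ below $b_n$. Then $\Vdash p_t\sqsubseteq\dot r\sqsubseteq^*p_{t''}$. Lemma 2.1(c) gives a stage $t'$ equivalent to $t''$ with $\Vdash\dot r\sqsubseteq p_{t'}$. By (5.1), $t'$ is as required. This proves the claim.

Starting from any stage, build a tower of length $\omega_1$, using the claim at successor steps. By bookkeeping, arrange that every pair $(\xi,F)$, with $\xi<\omega_1$ and $F\subseteq\bigcup_iY_i$ finite, is treated at unboundedly many steps. Let $t^*$ be the limit. We show that
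$$t^*\Vdash^*\text{for every $\xi$, every finite subset of $Y_{t^*}$ is contained in a set that is $\xi$-good for $p_{t^*}$.}\tag{5.2}$$

Fix $\xi$ and a finite $F_0\subseteq Y_{t^*}$. Consider the set of conditions $a=(j,b,w)\in\mathbb A_{\omega_1}$ such that
$$t_j\Vdash^*F_0\cup\operatorname{dom}w\text{ is $\xi$-good for }p_j.$$
This set belongs to $V$. It is dense, because lifting does not change $w$. So whenever $t^*\in G$, the filter $H$ contains $[a]_{\omega_1}$ for such an $a$. Then $t_j\in G$, and (L2) gives $p_j\sqsubseteq p_{t^*}$ off $\operatorname{dom}w$. By (5.1), $F_0\cup\operatorname{dom}w$ is $\xi$-good for $p_{t^*}$. This proves (5.2).

Return to $W$. The stages satisfying (5.2) are dense. So there is such a stage $t^*\in G$ with $q\sqsubseteq^*p_{t^*}$ and with the support of $q$ contained in $Y_{t^*}$. Choose a patch $s$ with domain in $Y_{t^*}$ such that $q\sqsubseteq q^*:=p_{t^*}[s]$. For each $\xi$ choose $F_\xi\supseteq\operatorname{dom}s$ that is $\xi$-good for $p_{t^*}$. It is then $\xi$-good for $q^*$. ∎

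Let $K\subseteq\mathbb Q$ be generic over $W$. Let $x:I\to2$ be the function determined by the conditions in $K$. For each $q\in\mathbb Q$, the conditions that extend $q$ or contradict it at some coordinate are dense. Hence $K=\{q\in\mathbb Q:q\sqsubseteq x\}$ and $W[K]=W[x]$. By density we also have
$$p_t\sqsubseteq^*x\quad\text{for every }t\in G.\tag{5.3}$$

**Proof of Theorem A(2).** Let $\dot f$ name a function from $\omega_1^W$ into a set of $W$. Let $D_\xi$ be the set of conditions deciding $\dot f(\xi)$. By Lemma 5.1 and density, some $q^*\in K$ has a sequence $\langle F_\xi:\xi<\omega_1\rangle\in W$ as in that lemma. Let $\varphi_\xi(\sigma)$ be the value of $\dot f(\xi)$ decided by $q^*[\sigma]$. Since $q^*[x\restriction F_\xi]\in K$, we have $f(\xi)=\varphi_\xi(x\restriction F_\xi)$. If $f$ maps into $\omega$, it is dominated by $\xi\mapsto\max\operatorname{ran}\varphi_\xi$. ∎

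It follows that every set of ordinals in $W[x]$ indexed by $\omega$, or by $\omega_1^W$, is covered by a set in $W$ of size at most $\aleph_0$, respectively $\aleph_1$. So $\omega_1$ and $\omega_2$ remain regular. By the $\aleph_3$-chain condition, **$\mathbb Q$ preserves all cofinalities**.

**Proof of Theorem A(4).** Let $\alpha\ne\beta$ and $q\in\mathbb Q$. There is $n$ with $q(\alpha,n)=*$, so $q$ has an extension assigning different bits to $(\alpha,n)$ and $(\beta,n)$. Hence the columns of $x$ are $\kappa$ distinct reals. For $\mu\in\{\aleph_0,\aleph_1\}$ this gives $2^\mu\ge(\kappa^\mu)^V$ in $W[x]$.

Conversely, by part (2), each function $\mu\to2$ in $W[x]$ is determined by $x$ and a sequence $\langle F_\xi,\varphi_\xi:\xi<\mu\rangle\in W$ with $\varphi_\xi:2^{F_\xi}\to2$. By (4.1) there are $(\kappa^\mu)^V$ such sequences. ∎

For part (3) we use the genericity of limits once more.

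**Lemma 5.2.** Let $\langle\sigma_\zeta:\zeta<\omega_1\rangle\in W$ be a sequence of finite partial functions from $I$ to $2$. If $Z=\{\zeta:\sigma_\zeta\subseteq x\}$ is uncountable, then $Z$ has an uncountable subset in $W$.

*Proof.* For some $t\in G$, the sequence has a $\mathbb B_t$-name in $V$ for which all the domains are forced to lie in $Y_t$. By density, $G$ contains the limit $t^*$ of a tower of length $\omega_1$ with $t_0\le t$. Write $p=p_{t^*}$.

For a finite partial function $\rho$ from $I$ to $2$ and a finite $E\subseteq I$, let $C(\rho,E)$ be the set of $\zeta$ such that $\rho\subseteq\sigma_\zeta$ and every $u\in\operatorname{dom}(\sigma_\zeta\setminus\rho)$ satisfies
$$u\notin E\quad\text{and}\quad p(u)\sqsubseteq\sigma_\zeta(u).$$
Define $C^=(\rho,E)$ in the same way, with $p(u)=\sigma_\zeta(u)$ in place of $p(u)\sqsubseteq\sigma_\zeta(u)$. These sets belong to $V[H\cap\mathbb B_{t^*}]\subseteq W$.

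We claim that, for each $\rho$, the forcing $\mathbb A_{\omega_1}$ of the tower forces:
$$\text{if $C(\rho,E)$ is uncountable for all finite $E$, then so is $C^=(\rho,E)$ for all finite $E$.}\tag{5.4}$$

Let $a=(i,b,w)$ force the hypothesis, and fix $E$ and $\eta<\omega_1$. Find $a'=(j,c,v)\le a$, an ordinal $\zeta>\eta$, and $\tau$ with domain disjoint from $\operatorname{dom}\rho$, such that
$$a'\Vdash\zeta\in C(\rho,E\cup\operatorname{dom}w)\ \text{ and }\ \sigma_\zeta=\rho\cup\tau.$$
By (T4), lifting and freezing, assume $\operatorname{dom}\tau\subseteq N_j\cap\operatorname{dom}v$. Then $v(u)\sqsubseteq\tau(u)$ on $\operatorname{dom}\tau$, by (L2). Also $c\le d:=\|\sigma_\zeta=\rho\cup\tau\|\in\mathbb B_0$, since otherwise $(j,c\wedge\neg d,v)$ would be an extension of $a'$ forcing the opposite.

Now $(j,c,v[\tau])$ is a condition: (A1) is vacuous on $\operatorname{dom}\tau$, and (A2) is preserved when values increase. It extends $a$, because $\operatorname{dom}\tau\cap\operatorname{dom}w=\emptyset$ and $p_j[v]\sqsubseteq p_j[v[\tau]]$. It forces $\zeta\in C^=(\rho,E)$. This proves (5.4).

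In $W[x]$, choose an uncountable $Z'\subseteq Z$ on which the $\sigma_\zeta$ form a $\Delta$-system, with root $\rho\subseteq x$. By (5.3), $p\sqsubseteq x$ off some finite set $E_0$. For each finite $E$, all but finitely many $\zeta\in Z'$ have $\operatorname{dom}(\sigma_\zeta\setminus\rho)$ disjoint from $E\cup E_0$, and so belong to $C(\rho,E)$. By (5.4), $C^=(\rho,E_0)$ is uncountable. It belongs to $W$ and is contained in $Z$. ∎

**Proof of Theorem A(3).** Let $A\subseteq\omega_1$ be uncountable, and apply part (2) to its characteristic function. In $W$, list without repetition as $\langle(\xi_\zeta,\sigma_\zeta):\zeta<\omega_1\rangle$ the pairs $(\xi,\sigma)$ with $\sigma\in2^{F_\xi}$ and $\varphi_\xi(\sigma)=1$. Then $A=\{\xi_\zeta:\sigma_\zeta\subseteq x\}$, and $\zeta\mapsto\xi_\zeta$ is finite-to-one. Apply Lemma 5.2. ∎

This completes the proof of Theorem A.

## 6. Applications

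**Proof of Corollary B.** Start with GCH and any $\kappa\ge\aleph_3$ of uncountable cofinality. In $W[x]$ we have $2^{\aleph_0}=\kappa$. The families $\omega^{\omega_1}\cap W$ and $[\omega_1]^{\omega_1}\cap W$ have size $\aleph_2$. By Theorem A(2) and (3), they have the required properties. ∎

**Lemma 6.1.** Let $X\in W$ be a space of size $\aleph_1$. In $W[x]$, give $X$ the topology generated by its open sets from $W$. If $X$ is a $\Delta$-space in $W$, it remains one in $W[x]$. The same holds for countable paracompactness.

*Proof.* Let $\langle D_n\rangle\in W[x]$ be a decreasing sequence of subsets of $X$ with empty intersection. Choose $g:X\to\omega$ in $W$ dominating $y\mapsto\min\{n:y\notin D_n\}$. The sets $D'_n=\{y:g(y)>n\}\supseteq D_n$ form a decreasing sequence in $W$ with empty intersection. Open sets witnessing the $\Delta$-property for $\langle D'_n\rangle$ in $W$ also witness it for $\langle D_n\rangle$.

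For the second assertion, let $\{U_n:n<\omega\}$ be an open cover in $W[x]$. For each $y\in X$ choose $n(y)$ and an open set $B(y)$ from $W$ with $y\in B(y)\subseteq U_{n(y)}$. By Theorem A(2), there is in $W$ an assignment to each $y$ of a finite set of pairs $(n,B)$, with $B$ an open neighbourhood of $y$, that includes $(n(y),B(y))$. Let $m(y)$ be the largest first coordinate in this finite set, and let $B'(y)$ be the intersection of the second coordinates.

The sets $U'_n=\bigcup\{B'(y):m(y)=n\}$ form an open cover in $W$, and $U'_n\subseteq U_0\cup\dots\cup U_n$. In $W$, take a locally finite open cover $\{O_n:n<\omega\}$ with $O_n\subseteq U'_n$. Then $\{O_n\cap U_k:k\le n<\omega\}$ is a locally finite open refinement of the original cover. ∎

**Proof of Corollary C.** Start with GCH and take $\kappa=\aleph_{\omega_1}$. Then $\kappa^{\aleph_0}=\kappa$ and $\kappa^{\aleph_1}=\kappa^+$. So in $W[x]$,
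$$2^{\aleph_0}=\aleph_{\omega_1}<2^{\aleph_1}=\aleph_{\omega_1+1}.$$
Hence there is no $Q$-set, and every separable normal Moore space is metrizable by Jones's theorem [Jo].

Let $X\subseteq2^\omega$ be a set of size $\aleph_1$ in $W$. Under $\mathrm{MA}_{\aleph_1}$ every set of reals of size $\aleph_1$ is a $Q$-set (see [Ta]). So $X$ is a $\Delta$-set in $W$. By Lemma 6.1, it is a $\Delta$-set in $W[x]$.

Consider the Cantor tree space $T_X=2^{<\omega}\cup X$. The points of $2^{<\omega}$ are isolated, and $r\in X$ has basic neighbourhoods $\{r\}\cup\{r\restriction n:n\ge m\}$. This is a separable locally compact Moore space, and it is normal if and only if $X$ is a $Q$-set (see [Ta]). In $W$ it is a normal Moore space, hence perfectly normal, hence countably paracompact. In $W[x]$ it is still countably paracompact by Lemma 6.1, but it is not normal. ∎

Our last result, taken with $\kappa=\aleph_2$, gives a $\Delta$-set that is not a $Q$-set together with $2^{\aleph_0}=\aleph_2$.

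**Proposition 6.2.** For every $\kappa\ge\aleph_2$, each set of reals $X\in W$ of size $\aleph_1$ is a $\Delta$-set but not a $Q$-set in $W[x]$.

*Proof.* As above, $X$ is a $\Delta$-set. In $W$, enumerate $X$ without repetition as $\{r_u:u\in\omega_1\times\omega\}$. Suppose that $\{r_u:x(u)=1\}=B\cap X$ for a $G_\delta$ set $B$ in $W[x]$.

By Theorem A(2), a real coding $B$ has the form $\Phi(x\restriction J)$, where the countable set $J\subseteq I$ and the continuous map $\Phi$ are coded in $W$. Some $q\in K$ forces that the $G_\delta$ set coded by $\Phi(\dot x\restriction J)$ meets $X$ in exactly $\{r_u:\dot x(u)=1\}$.

Choose $u\in(\omega_1\times\omega)\setminus J$ with $q(u)=*$. Interchanging $0$ and $1$ at $u$ is an automorphism of $\mathbb Q$ fixing $q$. So flipping $x(u)$ gives another generic extending $q$. This generic yields the same set $B$ but a different subset of $X$, a contradiction. ∎

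**Remark.** Theorem A also gives Corollary C's negative answer with a regular continuum, starting from a suitable failure of the singular cardinal hypothesis. Suppose that $V$ satisfies the hypotheses of Theorem A and has a strong limit cardinal $\lambda$ of cofinality $\omega_1$ with $2^\lambda>\lambda^+$. Taking $\kappa=\lambda^+$ gives a $\Delta$-set together with $2^{\aleph_0}=\lambda^+<2^{\aleph_1}$.

## References

[CR] R. R. Carvalho and V. O. Rodrigues, *On products of $\Delta$-sets*, arXiv:2312.13973.

[GKSW] M. Goldstern, J. Kellner, S. Shelah and W. Wohofsky, *Borel conjecture and dual Borel conjecture*, Trans. Amer. Math. Soc. 366 (2014), 245–307.

[Gr] S. Grigorieff, *Combinatorics on ideals and forcing*, Ann. Math. Logic 3 (1971), 363–394.

[JP1] T. Jech and K. Prikry, *Ideals over uncountable sets: application of almost disjoint functions and generic ultrapowers*, Mem. Amer. Math. Soc. 18 (1979), no. 214.

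[JP2] T. Jech and K. Prikry, *Cofinality of the partial ordering of functions from $\omega_1$ into $\omega$ under eventual domination*, Math. Proc. Cambridge Philos. Soc. 95 (1984), 25–32.

[Je] R. B. Jensen, *Definable sets of minimal degree*, in: Mathematical Logic and Foundations of Set Theory, North-Holland, 1970, 122–128.

[Jo] F. B. Jones, *Concerning normal and completely normal spaces*, Bull. Amer. Math. Soc. 43 (1937), 671–677.

[Kn] R. W. Knight, *$\Delta$-sets*, Trans. Amer. Math. Soc. 339 (1993), 45–60.

[Ko] P. Koszmider, *On the existence of strong chains in $\wp(\omega_1)/\mathrm{Fin}$*, J. Symbolic Logic 63 (1998), 1055–1062.

[LS] A. Leiderman and P. Szeptycki, *On $\Delta$-spaces*, Israel J. Math. (2025); arXiv:2307.16047.

[Mi] A. W. Miller, *Some interesting problems*, arXiv:math/9604209.

[Pr] T. C. Przymusiński, *Normality and separability of Moore spaces*, in: Set-Theoretic Topology, Academic Press, 1977, 325–337.

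[Re] G. M. Reed, *Set-theoretic problems in Moore spaces*, in: Open Problems in Topology, North-Holland, 1990, 163–181.

[Ta] F. D. Tall, *Normality versus collectionwise normality*, in: Handbook of Set-Theoretic Topology, North-Holland, 1984, 685–732.

[Ve] B. Veličković, *CCC posets of perfect trees*, Compositio Math. 79 (1991), 279–294.

[vdV] T. van der Vlugt, *Cardinal characteristics on bounded generalised Baire spaces*, arXiv:2307.14118.

[Wa] W. S. Watson, *Separation in countably paracompact spaces*, Trans. Amer. Math. Soc. 290 (1985), 831–842.
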